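\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sinc}{sinc}
\newtheorem{Theo}{Theorem}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Prop}[Theo]{Proposition}

\begin{document}
\title{Finite-size scaling of the transmission at the Anderson transition on a regular tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the Anderson model on the first $n$ generations of a tree in which every vertex has $K\ge2$ children, with perfect wires attached to the root and to the boundary. Monthus and Garel predicted that at the localization transition, the transmission $T_n$ decays like a stretched exponential. We prove that $\log T_n+(3\pi^2\sigma^2n)^{1/3}$ is tight at the critical point of Abou-Chacra, Anderson and Thouless, where $\sigma$ is computed from their transfer operator. We also find $\log T_n$ up to a tight error throughout the critical window, which has width $n^{-2/3}$. The results hold for every $K$, and for a class of potentials containing the uniform, Gaussian and Cauchy laws.
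\end{abstract}

{\small MSC: Primary 82B44; Secondary 60J80, 47B80

Keywords: Anderson model, Landauer transmission, finite-size scaling, moving boundary}

\section{Introduction}

Take a rooted tree in which every vertex has $K\ge2$ children. The Anderson model is the operator $(H\psi)(v)=V_v\psi(v)-\sum_{w\sim v}\psi(w)$, where the $V_v$ are independent and identically distributed. Fix an energy $E\in\R$. Following Miller and Derrida \cite{MD}, we keep generations $0,\dots,n-1$, make each vertex of generation $n$ the first site of a semi-infinite wire, and attach one more wire to the root. The wires have constant potential $E$. A wave of energy $E$ is sent in towards the root, and the \emph{transmission} $T_n$ is the fraction of its current that is not reflected.

The ratios $\Gamma_v=\psi(v)/\psi(\text{parent of }v)$ equal $i$ in generation $n$. At the earlier vertices they satisfy
\begin{equation}\label{rec}
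\Gamma_v=-\Big(\omega_v+\sum_{w\text{ child of }v}\Gamma_w\Big)^{-1},\qquad \omega_v=E-V_v.
\end{equation}
If $\Gamma_n$ denotes the value at the root, then
\[
T_n=1-\Big|\frac{\Gamma_n-i}{\Gamma_n+i}\Big|^2=\frac{4\im\Gamma_n}{|\Gamma_n+i|^2}.
\]
Using other wires replaces $i$ by another point of the upper half-plane $\HH$. By the Schwarz--Pick lemma, this changes $\log T_n$ by a bounded amount.

The study of \eqref{rec} goes back to Abou-Chacra, Anderson and Thouless \cite{AAT}, who located the localization transition by a linear stability argument. Localization at strong disorder was proved by Aizenman and Molchanov \cite{AM}, and delocalization at weak disorder by Klein \cite{Klein}. Aizenman and Warzel \cite{AW} gave almost complementary criteria for the two phases, which Bapst \cite{Bapst} evaluated for large $K$. Aggarwal and Lopatto \cite{AL} proved that for large $K$ and a class of unbounded potentials there are sharp mobility edges, as predicted in \cite{AAT}.

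These theorems do not describe the transition point itself. Monthus and Garel \cite{MG} simulated $T_n$ near the transition and compared it with a travelling wave in front of an absorbing wall, a problem studied by Derrida and Simon \cite{DS}. They proposed a finite-size scaling form for $\log T_n$, and a stretched exponential decay at criticality whose exponent they were unable to measure directly. We know of no proof of either prediction. For the vertex-reinforced jump process on a tree, a related model with an exact description by a branching random walk, Rapenne \cite{Rap} found the leading order of a critical decay of this kind, and Poudevigne and Wildemann \cite{PW} studied the near-critical phase.

We now state our assumptions. Let $\omega=E-V$ have a density $\rho$. We suppose that for some $A<\infty$ and $\kappa\in[0,A]$,
\begin{equation}\label{hyp}
\begin{gathered}
\rho\text{ has total variation at most }A,\qquad \PP(|\omega|\le2\sqrt K)\ge1/A,\\
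|x^2\rho(x)-\kappa|\le A|x|^{-1/2}\quad\text{for }|x|\ge1.
\end{gathered}
\end{equation}
This covers uniform, Gaussian and Cauchy potentials, at every energy in the interior of the spectrum.

For a law $\mu$ on $\HH\cup\R$, let $\cR\mu$ be the law of $-1/(\omega+z_1+\dots+z_K)$, where the variables are independent and each $z_j$ has law $\mu$. Since $\cR\mu(|z|>t)\le 2A/t$, Schauder's theorem gives a law $m$ on $\R$ with $\cR m=m$. Fix any such $m$, and put $q=\rho*m^{*(K-1)}$. Let $\Lambda(s)$ be the leading eigenvalue of the operator
\begin{equation}\label{AATop}
g\longmapsto\int q(\,\cdot+1/x)\,|x|^{-2s}g(x)\,dx
\end{equation}
of \cite{AAT}. It is constructed in Section \ref{s:eig}, where we check that $\Lambda(s)=\Lambda(1-s)$. Define
\[
\eps=\log\big(K\Lambda(\tfrac12)\big),\qquad \sigma^2=(\log\Lambda)''(\tfrac12)>0.
\]
The critical point of \cite{AAT} is $\eps=0$, and the localized side is $\eps<0$.

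Define $L_\eps(t)\ge0$ by
\begin{equation}\label{Ldef}
\int_0^{L_\eps(t)}\frac{x^2\,dx}{\pi^2\sigma^2-2\eps x^2}=t.
\end{equation}
Then $L_0(t)=(3\pi^2\sigma^2t)^{1/3}$. For $\eps\ne0$, writing $L=L_\eps(t)$ and $L_*=\pi\sigma/\sqrt{2|\eps|}$, we have
\[
2|\eps|t=\begin{cases}L-L_*\arctan(L/L_*)&\text{if }\eps<0,\\ L_*\tanh^{-1}(L/L_*)-L&\text{if }\eps>0.\end{cases}
\]

\begin{Theo}\label{thm1}
Assume \eqref{hyp}, and let $a>0$. There are positive constants $c$ and $C$, depending only on $K$, $A$ and $a$, such that whenever $n\ge1$ and
\begin{equation}\label{window}
|\eps|\le an^{-2/3},
\end{equation}
we have
\[
\PP\big(|\log T_n+L_\eps(n)|>x\big)\le Ce^{-cx}\qquad\text{for all }x\ge0.
\]
In particular, if $\eps=0$, then $\{\log T_n+(3\pi^2\sigma^2n)^{1/3}\}_{n\ge1}$ is tight.
\end{Theo}

Since $L_\eps(n)=n^{1/3}L_{\eps n^{2/3}}(1)$, Theorem \ref{thm1} gives the stretching exponent $1/3$, the finite-size exponent $3/2$, and the scaling function on both sides of the transition. It also shows that there is no logarithmic correction. We deduce it from the following estimate of fractional moments.

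\begin{Theo}\label{thm2}
Assume \eqref{hyp} and \eqref{window}, and let $0<s<1/2$. There are positive constants $c$ and $C$, depending only on $K$, $A$, $a$ and $s$, such that
\[
ce^{-sL_\eps(n)}\le\E[(\im\Gamma_n)^s]\le Ce^{-sL_\eps(n)}.
\]
\end{Theo}

In both theorems the distance to the transition is measured by $\eps$. We do not study, for general $\rho$, how $\eps$ depends on the strength of the disorder. For Cauchy potentials at the band centre, the result can be stated directly in terms of that strength.

\begin{Cor}\label{cor}
Let $K\ge2$ and $E=0$, and let $V$ be a centred Cauchy variable of scale $W$. Take for $m$ the centred Cauchy fixed point of $\cR$. Then $\eps$ vanishes at exactly one value $W_c\in(0,\infty)$, and $\gamma=-\eps'(W_c)$ is positive. If $W=W_c+xn^{-2/3}$, then
\[
\log T_n+n^{1/3}L_{-\gamma x}(1)
\]
is tight as $n\to\infty$, uniformly for bounded $x$. Here \eqref{Ldef} is used with $\sigma=\sigma(W_c)$.
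\end{Cor}

\subsection{Main ingredients of the proof}

The guiding idea comes from Berestycki, Liu, Mallein and Schweinsberg \cite{BLMS}, who build on \cite{Kesten,BBS}. They study slightly subcritical branching Brownian motion in a strip whose width is tied to the logarithm of the population size. The lowest Dirichlet eigenvalue of the strip then gives a differential equation for the width, and the solution is accurate to order one. Up to scaling, their curve is $L_\eps$ with $\eps<0$; the curve with $\eps>0$ appears in their paper as a conjecture. In our problem the strip becomes a ball in the hyperbolic plane. There are no independent particles to count, and the boundary of the ball has to be extracted from the nonlinearity in \eqref{rec}.

Several other ingredients are also known. The exponents $s=\frac12+i\theta$ are central to the work of Zirnbauer \cite{Z} and of Mirlin and Fyodorov \cite{MF} on the infinite tree. The passage from complex to real solutions through Cauchy laws is classical; see \cite{MD,AW2}. Hyperbolic geometry was applied to \eqref{rec} in \cite{FHS}. Our treatment of \eqref{AATop} follows the theory of random matrix products \cite{BL}.

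We write $\jp z=(1+|z|^2)^{1/2}$, $\sinc x=(\sin x)/x$ and $\mu(f)=\int f\,d\mu$. We fix a small $\beta\in(0,1/16]$, as allowed by Lemma \ref{l:eig}, and put $s_0=\frac12-\beta$. Constants $c$ and $C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $K$, $A$, $a$, $\beta$ and the exponent in Theorem \ref{thm2}. For $z\in\HH$, set
\[
d(z)=\log\big(\jp z^2/\im z\big)\ge\log2.
\]
This is within $\log 2$ of the hyperbolic distance from $i$ to $z$.

Let $\chi$ be a standard Cauchy variable. The \emph{projection} of a measure on $\HH\cup\R$ is obtained by replacing each point $z$ by $\re z+\chi\im z$. Projection commutes with sums of independent variables and with real M\"obius maps preserving $\HH$, and hence with $\cR$. Call a law \emph{adapted} if its projection is $m$. Then $\cR$ preserves adapted laws. By Lemma \ref{l:m} below, there are a constant $c_0\in(0,\frac12]$ and a probability density $\varrho$ on $\R$ such that
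\[
\mu_0=c_0\delta_i+(1-c_0)\varrho
\]
is adapted. Let $\hG_n$ have the law $\mu_n=\cR^n\mu_0$. Thus $\hG_n$ describes a tree in which a random set of wires has been closed. Our first proposition says that this makes little difference, and that deepening the tree cannot increase the moments by much.

\begin{Prop}\label{p:bc}
Assume \eqref{hyp}. For $0<s<1$ and all $n,k\ge0$,
\[
\E[(\im\hG_n)^s]\asymp\E[(\im\Gamma_n)^s],\qquad \E[(\im\hG_{n+k})^s]\le C\,\E[(\im\hG_n)^s].
\]
\end{Prop}

The radius of our ball is the nondecreasing sequence
\[
r_n=\max\Big\{6,\ \max_{j\le n}\Big(-\frac1{s_0}\log\E[(\im\hG_j)^{s_0}]\Big)\Big\}.
\]
By Proposition \ref{p:bc},
\begin{equation}\label{rn}
\E[(\im\hG_n)^{s_0}]\asymp e^{-s_0r_n}.
\end{equation}
In Section \ref{s:lin} we construct functions $\phi_s$ on $\HH\cup\R$ which vanish on $\R$ and satisfy
\begin{equation}\label{eigen}
\int\phi_s\Big(-\frac1{z+u}\Big)q(u)\,du=\Lambda(s)\phi_s(z).
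\end{equation}
The function $\phi=\phi_{1/2}$ is positive on $\HH$. For $0\le\theta\le\beta$, put
\[
M_n(\theta)=\re\mu_n(\phi_{1/2+i\theta}),\qquad M_n=M_n(0),\qquad\lambda(\theta)=K\Lambda(\tfrac12+i\theta).
\]
Our second proposition says that the nonlinearity acts on these quantities as an absorbing sphere of radius $r_n+O(1)$.

\begin{Prop}\label{p:step}
Assume \eqref{hyp}. There is a constant $\eps_0>0$ such that if $|\eps|\le\eps_0$, then for all $n\ge0$,
\begin{equation}\label{typ}
\PP(\im\hG_n\ge ce^{-r_n})\ge c,\qquad r_{n+1}\le r_n+C.
\end{equation}
Moreover, there are numbers $D_n\asymp r_ne^{-r_n/2}$ such that for $0\le\theta\le\beta$,
\begin{equation}\label{step}
M_{n+1}(\theta)=\lambda(\theta)M_n(\theta)-D_n\big(\sinc(\theta r_n)+O(\theta)\big).
\end{equation}
\end{Prop}

To prove Theorem \ref{thm2} we follow the mode $\theta\approx\pi/r_n$, for which the last term of \eqref{step} nearly vanishes. A higher mode is used to show that this one is comparable to $M_n$.

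\subsection{Heuristic derivation of $L_\eps(\cdot)$}

This subsection is not used in the proofs. Suppose that one child in \eqref{rec} has a much larger imaginary part than its siblings. The siblings may then be treated as real, and the recursion along that line of descent is the random walk $z\mapsto-1/(z+U)$ on $\HH$, where $U$ has density $q$. When paths are weighted by $\phi$, the total weight is multiplied by $e^\eps$ in each generation, and $d(z)$ behaves like the modulus of a three-dimensional Brownian motion with variance $\sigma^2$.

If the typical imaginary part is $e^{-r}$, then a line of descent loses its influence when $d(z)$ reaches $r$. Absorption on the sphere of radius $r$ removes weight at rate $\pi^2\sigma^2/(2r^2)$. On the other hand, $\phi(z)$ is about $e^{-d(z)/2}$, so the total weight should be about $e^{-r/2}$. Comparing the two descriptions gives
\[
r'=\frac{\pi^2\sigma^2}{r^2}-2\eps,\qquad r(0)=0,
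\]
whose solution is \eqref{Ldef}.

\subsection{Organization of the paper}

Section \ref{s:lin} concerns the linearized recursion. In Section \ref{s:mom} we prove Propositions \ref{p:bc} and \ref{p:step}, together with a rough upper bound on $r_n$. Section \ref{s:main} contains the proofs of Theorem \ref{thm2}, Theorem \ref{thm1} and Corollary \ref{cor}, in this order.

\section{Eigenfunctions of the linearized recursion}\label{s:lin}

\subsection{Properties of $m$ and $q$}

We identify $\mathbb S=\R\cup\{\infty\}$ with a circle through $y=\tan(t/2)$. The map $y\mapsto-1/y$ is then a rotation, and $\jp y^{-2}dy=dt/2$. We will use the following observation. If $F$ is locally Lipschitz on $\R$ and
\begin{equation}\label{holder}
|F(y)-F(\infty)|\le C\jp y^{-1/2},\qquad|F'(y)|\le C\jp y^2,
\end{equation}
then $F$ is H\"older continuous on $\mathbb S$ with exponent $1/10$. Indeed, for two points at a small angular distance $h$, use the first bound if they are within $2h^{1/5}$ of $\infty$, and the second bound otherwise. Below, ``H\"older'' refers to this exponent and to a norm bounded by a constant.

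\begin{Lemma}\label{l:m}
The law $m$ has a density, $m(x)\asymp q(x)\asymp\jp x^{-2}$, and $\jp x^2m(x)$ is H\"older. For given $K$ and $A$, the possible densities $q$ form a compact subset of $L^1(\R)$.
\end{Lemma}

\begin{proof}
Let $\tilde q=q*m$. The equation $\cR m=m$ reads $m(x)=x^{-2}\tilde q(-1/x)$, so $m(x)\le A/x^2$. A convolution of at most $K+1$ probability densities that are $O(x^{-2})$ is again $O(x^{-2})$. Hence $q$ and $\tilde q$ are $O(\jp x^{-2})$, and then so is $m$. Since $\rho$ has bounded variation and $m$ is bounded, $q$ and $\tilde q$ are uniformly Lipschitz.

By Helly's theorem and tightness, the admissible pairs $(\rho,m)$ form a compact set, with the $L^1$ topology for $\rho$ and the weak topology for $m$. By the bounds just proved, $q$ depends continuously on the pair, both locally uniformly and in $L^1$. This gives the last assertion.

The support of $m$ in $\mathbb S$ is mapped into itself by $x\mapsto-1/(v+Kx)$ for every $v$ in the support of $\rho$. For all but countably many $v\in(-2\sqrt K,2\sqrt K)$, this map is conjugate to an irrational rotation. By \eqref{hyp}, $m$ therefore has full support. As $\rho$ is bounded below on some interval, $q$ is positive everywhere. By compactness, $q$ and $\tilde q$ are uniformly bounded below on each bounded set. It follows that $m(x)\ge c/x^2$ for $|x|\ge1$. Convolving gives $q(x),\tilde q(x)\ge c\jp x^{-2}$, and then $m(x)\ge c\jp x^{-2}$.

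Finally, consider bounded probability densities $g$ for which $x^2g(x)=\kappa_g+O(|x|^{-1/2})$ as $|x|\to\infty$. This class is closed under convolution. To see this, note that the regions $|u|\le|x|/2$ and $|x-u|\le|x|/2$ contribute $\kappa_g+O(|x|^{-1/2})$ and $\kappa_h+O(|x|^{-1/2})$ to $x^2\int g(x-u)h(u)\,du$, and the rest contributes $O(1/|x|)$. The class contains $\rho$, and it contains $m$ because $\tilde q$ is Lipschitz. So it contains $\tilde q$, and $F(y)=\jp y^2\tilde q(y)$ satisfies \eqref{holder}. It remains to note that $\jp x^2m(x)=F(-1/x)$.
\end{proof}

\subsection{The leading eigenvalue}\label{s:eig}

For $g\in\{q,\rho\}$, $f\in C(\mathbb S)$ and $|s-\frac12|\le\frac18$, define
\[
\cL^g_sf(y)=\int\Big(\frac{\jp y}{\jp{y-u}}\Big)^{2-2s}f\Big(\frac1{u-y}\Big)g(u)\,du,\qquad \cL_s^gf(\infty)=f(0).
\]
Write $\cL_s=\cL_s^q$. Multiplication by $\jp y^{2s-2}$ conjugates $\cL_s$ to the operator \eqref{AATop}.

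\begin{Lemma}\label{l:eig}
For every sufficiently small $\beta$, depending only on $K$ and $A$, there are analytic maps $s\mapsto\Lambda(s)$ and $s\mapsto f_s\in C(\mathbb S)$ on $|s-\frac12|\le2\beta$ such that $\cL_sf_s=\Lambda(s)f_s$ and the following hold.
\begin{enumerate}
\item[(i)] The functions $f=f_{1/2}$ and $\cL^\rho_{1/2}f$ are H\"older and $\asymp1$. Also $|f_s-f|\le f/2$, and $f_s$ is real when $s$ is real.
\item[(ii)] We have $\Lambda(s)=\Lambda(1-s)$ and $\Lambda(\frac12)\asymp\sigma\asymp1$. For $0\le\theta\le\beta$, the number $\lambda(\theta)$ is positive, and
\begin{equation}\label{lambda}
\log\lambda(\theta)=\eps-\tfrac12\sigma^2\theta^2+O(\theta^4),\qquad \log\lambda(\theta)\le\eps-\tfrac14\sigma^2\theta^2.
\end{equation}
Moreover, $\log(K\Lambda(s_0))\ge\eps+\sigma^2\beta^2/4$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\|h\|_\infty\le1$ and $|y|\ge2$. The weight in the definition of $\cL_s^g$ has modulus at most $1+(\jp y/\jp{y-u})^{5/4}$, so the region $|u|>|y|/2$ contributes $O(|y|^{-3/4})$. On $|u|\le|y|/2$ the weight is $1+O(|u/y|)$. Therefore
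\[
|\cL_s^gh(y)-h(0)|\le C|y|^{-1/2}+C\sup_{|x|\le2/|y|}|h(x)-h(0)|.
\]
Also, $\cL_s^gh$ is $\jp y^{2-2s}$ times the convolution of $g$ with a bounded function. Since $g$ has bounded variation, $|(\cL_s^gh)'(y)|\le C\jp y^2$ on $\R$. So $\cL^g_s$ is a bounded analytic family of operators on $C(\mathbb S)$, and $\cL_s^g\cL_sh$ is H\"older by \eqref{holder}. The same splitting shows that $\cL_s$ depends continuously in norm on $q\in L^1$, within the set described in Lemma \ref{l:m}.

The operator $\cL_{1/2}^2$ is thus compact, and it maps nonzero nonnegative functions to strictly positive ones. By the Krein--Rutman theorem \cite[Theorem 19.3]{Deim}, the spectral radius of such an operator is an algebraically simple eigenvalue with a strictly positive eigenfunction $f$. Hence $f$ is an eigenfunction of $\cL_{1/2}$ for a simple isolated eigenvalue $\Lambda(\frac12)>0$. A simple isolated eigenvalue and its eigenfunction, normalized by $f_s(0)=1$, depend analytically on the operator \cite[Chapter VII]{Kato}. This gives $\Lambda(s)$, $f_s$ and (i). The bounds are uniform by the compactness in Lemma \ref{l:m}.

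Consider the symmetric bilinear form $B(h_1,h_2)=\int h_1(y)h_2(1/y)\jp y^{-2}dy$. We have
\begin{equation}\label{B}
B(\cL_sh_1,h_2)=\iint\frac{h_1(-1/v)}{\jp v^{2-2s}}\,\frac{h_2(-1/w)}{\jp w^{2s}}\,q(-v-w)\,dv\,dw=B(h_1,\cL_{1-s}h_2).
\end{equation}
As $B(f_s,f_{1-s})\ne0$ near $s=\frac12$, it follows that $\Lambda(s)=\Lambda(1-s)$. Together with $\Lambda(\bar s)=\overline{\Lambda(s)}$, this shows that $\lambda(\theta)$ is real and even.

To see that $\sigma^2>0$, take $s$ real and set
\[
J_s(y,u)=(2-2s)\log\frac{\jp y}{\jp{y-u}}+\log f_s\Big(\frac1{u-y}\Big)-\log f_s(y)-\log\Lambda(s).
\]
Then $\int e^{J_s(y,u)}q(u)\,du=1$. Consider the Markov chain that moves from $y$ to $1/(u-y)$, where $u$ has density $e^{J_{1/2}(y,u)}q(u)$. By \eqref{B}, it has a stationary density proportional to $f(y)f(1/y)\jp y^{-2}$. Differentiate the integral identity twice at $s=\frac12$ and average over $y$ under this density. The terms containing $\partial_s^2\log f_s$ cancel, which leaves $\sigma^2=\E[(\partial_sJ_s|_{s=1/2})^2]$. This is positive because $\partial_sJ_s$ is unbounded in $u$. Compactness gives $\sigma\asymp1$, and the rest of (ii) follows from Taylor's formula.
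\end{proof}

\subsection{Estimating the functions $\phi_s$}

For $z\in\HH$, define
\[
P(z,y)=\frac{\jp y^2\im z}{|z+y|^2},\qquad\cP_sh(z)=\int P(z,y)^sh(y)\frac{dy}{\jp y^2},
\]
and let $\cP_sh=0$ on $\R$. Using $P(-1/z,y)=P(z,-1/y)$ and changing variables, we find
\[
\int\cP_sh\Big(-\frac1{z+u}\Big)g(u)\,du=\cP_s\cL_s^gh(z).
\]
Set
\[
\phi_s=\cP_sf_s,\qquad\tilde f_s=\cL_s^\rho f_s,\qquad\Phi_s=\cP_s\tilde f_s.
\]
Then \eqref{eigen} holds, and $\E[\phi_s(-1/(z+\omega))]=\Phi_s(z)$.

\begin{Lemma}\label{l:sinc}
Let $z\in\HH$, $d=d(z)$ and $0\le\theta\le\beta$. Then $|\log P(z,y)|\le d$ for all $y$, and
\[
\cP_{1/2}1(z)\asymp\phi(z)\asymp de^{-d/2},\qquad\cP_{s_0}1(z)\asymp\phi_{s_0}(z)\asymp\Phi_{s_0}(z)\asymp e^{-s_0d}.
\]
If $h$ is H\"older, then
\begin{equation}\label{sinch}
\cP_{1/2+i\theta}h(z)=\sinc(\theta d)\,\cP_{1/2}h(z)+O(\theta\phi(z)).
\end{equation}
Consequently,
\begin{equation}\label{sincphi}
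\phi_{1/2+i\theta}(z)=\big(\sinc(\theta d)+O(\theta)\big)\phi(z),\qquad|\partial_\theta\phi_{1/2+i\theta}(z)|\le Cd\,\phi(z).
\end{equation}
\end{Lemma}

\begin{proof}
Define $\ell\ge0$ by $2\cosh\ell=e^d$, so that $d-\log2\le\ell\le d$. The function $P$ is the Poisson kernel of the disc. After a rotation of the angle $t$, it takes the form
\[
P^{-1}=e^{-\ell}\cos^2(t/2)+e^{\ell}\sin^2(t/2),\qquad|t|\le\pi.
\]
The bound on $\log P$ and the orders of magnitude follow from this formula.

Since $P^{1/2}\le Ce^{-d/2}/|t|$, replacing $h$ by its value at $t=0$ changes the measure $P^{1/2}h\,dt$ by $O(e^{-d/2})$ in total variation. The image of $P^{1/2}dt/2$ under $x=\log P$ is
\[
e^{-\ell/2}\big[(1-e^{-\ell-x})(1-e^{x-\ell})\big]^{-1/2}dx,\qquad|x|<\ell.
\]
Hence the image of $P^{1/2}h\,dt/2$ is a multiple of Lebesgue measure on $[-d,d]$, plus a measure on $[-d,d]$ of total variation $O(e^{-d/2})$. The function $e^{i\theta x}-\sinc(\theta d)$ has integral zero over $[-d,d]$ and is bounded there by $2\theta d$. This proves \eqref{sinch}. Finally, \eqref{sincphi} follows because $\|\partial_sf_s\|_\infty\le C$ for $|s-\frac12|\le\beta$.
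\end{proof}

\section{Moment estimates for the nonlinear recursion}\label{s:mom}

\subsection{Changing the boundary condition and proof of Proposition \ref{p:bc}}

\begin{proof}[Proof of Proposition \ref{p:bc}]
The case $n=0$ follows from the tail bound on $\cR\mu$, so let $n\ge1$. Fix the potentials in generations $0,\dots,n-1$. Let $g(\mathbf z)$ be the value that \eqref{rec} gives at the root when generation $n$ carries the values $\mathbf z=(z_x)$. The derivative $\partial_xg$ is the product of $\Gamma_v^2$ over the strict ancestors $v$ of $x$. Since $\im\Gamma_v=|\Gamma_v|^2\sum_w\im\Gamma_w$, we have
\begin{equation}\label{ward}
\im g=\sum_x|\partial_xg|\im z_x.
\end{equation}
For $\delta>0$, let $g_\delta$ be obtained from $g$ by adding $i\delta$ to every argument. In each variable separately, $g_\delta$ is a M\"obius map from $\HH\cup\R$ into $\HH$. This map is bounded, because the root has a second child whose value has positive imaginary part. Put $p_x=|\partial_xg_\delta|\im z_x/\im g_\delta$. By \eqref{ward}, $\sum_xp_x\le1$.

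Let $0<s\le1$ and $F=(\im g_\delta)^s$. We claim that, with all other variables fixed,
\begin{equation}\label{oneleaf}
\Big|\int F\,\varrho(dz_x)-F|_{z_x=i}\Big|\le C\,(p_xF)|_{z_x=i}.
\end{equation}
Write $p=p_x|_{z_x=i}\in(0,1]$, and use the disc coordinate $w=(z_x-i)/(z_x+i)$. After a rotation of the disc, the positive harmonic function $h=\im g_\delta/(\im g_\delta|_{z_x=i})$ has the form
\[
h(w)=1+\im\frac{\alpha w}{1-\zeta w},\qquad|\alpha|=2p,\quad0\le\zeta<1.
\]
As $|1-\zeta w|\ge|1-w|/2$, we get $|h(e^{it})-1|\le Cp/|t|$ and $h(1-p)\le5$. Poisson's formula at the point $1-p$ then gives $\int_{|t|\le p}h(e^{it})\,dt\le Cp$. We now use
\[
0\le1+s(h-1)-h^s\le\min\{(h-1)^2,\,1+h\},
\]
taking the first bound for $|t|>p$ and the second for $|t|\le p$. This yields $\int|h^s-1-s(h-1)|\,dt\le Cp$. By Lemma \ref{l:m}, the density $\tilde\varrho$ of $\varrho$ in the variable $t$ is H\"older. Since $h-1$ has mean zero on the circle,
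\[
\int(h-1)\tilde\varrho\,dt=\int(h-1)\big(\tilde\varrho(t)-\tilde\varrho(0)\big)\,dt=O(p).
\]
These two estimates prove \eqref{oneleaf}.

Let $\E_u$ denote expectation when the $z_x$ are independent with law $u\delta_i+(1-u)\varrho$. Repeated use of \eqref{oneleaf} shows that $\E_uF$ is finite. It is a polynomial in $u$. Differentiating as in Russo's formula, and noting that $p_x=0$ when $z_x$ is real, we obtain
\[
\Big|\frac d{du}\E_uF\Big|\le C\sum_x\E_u[p_xF\mid z_x=i]=\frac Cu\,\E_u\Big[F\sum_xp_x\Big]\le\frac Cu\,\E_uF.
\]
Integration from $c_0$ to $1$ gives
\begin{equation}\label{harnack}
\E_{c_0}[(\im g_\delta)^s]\asymp(\im g_\delta(i,\dots,i))^s,
\end{equation}
uniformly in $n$, $\delta$ and the potentials. For $s<1$ we may let $\delta\to0$, because the case $s=1$ provides uniform integrability. Averaging over the potentials proves the first assertion.

For the second, let the $z_x$ be independent with law $\mu_k$. A bounded harmonic function that is continuous up to $\R$ has the same mean under a law and under its projection. Both $\mu_k$ and $\mu_0$ project to $m$. Changing one variable at a time, we see that the mean of $\im g_\delta$ equals $\E_{c_0}[\im g_\delta]$. By \eqref{harnack} with $s=1$ and Fatou's lemma, the conditional mean of $\im\hG_{n+k}$, given the potentials in the first $n$ generations, is at most $C\im\Gamma_n$. Jensen's inequality and the first assertion complete the proof.
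\end{proof}

\subsection{The nonlinear term and proof of Proposition \ref{p:step}}

Let $z_1,\dots,z_K\in\HH\cup\R$ have imaginary parts $\eta_1,\dots,\eta_K$ and sum $S=\xi+i\eta$. Define
\[
\Delta_s=\sum_{j=1}^K\E_\chi\big[\Phi_s(\xi+i\eta_j+(\eta-\eta_j)\chi)\big]-\Phi_s(S).
\]
In the $j$th term, all the points other than $z_j$ have been replaced by their projections. So if the $z_j$ are independent with an adapted law $\mu$, then this term has mean $\Lambda(s)\mu(\phi_s)$, by \eqref{eigen}. We obtain the exact identity
\begin{equation}\label{exact}
\cR\mu(\phi_s)=K\Lambda(s)\,\mu(\phi_s)-\E[\Delta_s].
\end{equation}
Note that $\Delta_s=0$ unless at least two of the $\eta_j$ are positive. When $\eta>0$, put $p_j=\eta_j/\eta$ and $b=1-\max_jp_j$.

\begin{Lemma}\label{l:delta}
For $\eta>0$ and $0\le\theta\le\beta$,
\begin{gather}
|\Delta_{s_0}|\le C(b\eta)^{s_0},\qquad|\Delta_{1/2+i\theta}|\le Cb^{s_0}\phi(S),\qquad\Delta_{1/2}\ge c\sqrt b\,\phi(S),\label{d1}\\
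|\Delta_{1/2+i\theta}-\sinc(\theta d(S))\Delta_{1/2}|\le C\theta\,b^{1/2-2\beta}(1+\log^+\eta)\,\phi(S).\label{d2}
\end{gather}
\end{Lemma}

\begin{proof}
By the definition of $\Phi_s$,
\begin{equation}\label{dint}
\Delta_s=\int P(S,y)^s\,k_s\Big(\frac{y+\xi}\eta\Big)\tilde f_s(y)\frac{dy}{\jp y^2},\qquad k_s(t)=\sum_{j=1}^K\E[Q_{p_j}^s]-1,
\end{equation}
where
\[
Q_p=\frac{p\jp t^2}{(t+x)^2+p^2},\qquad x=(1-p)\chi.
\]
Let $k_\infty=\sum_j\sqrt{p_j}-1$, so that $k_\infty\asymp\sqrt b$. We claim that for $|\re s-\frac12|\le\beta$ and $|\im s|\le1$,
\begin{equation}\label{k}
|k_s(t)|\le Cb^{s_0},\qquad0\le k_{1/2}(t)-k_\infty\le C\jp t^{-1/2}.
\end{equation}

If $|x+t|\ge\jp t/2$, then $Q_p\le4p$. Otherwise $\jp x\ge\jp t/2$. Using $|Q_p^s|\le Q_p^{1/2-\beta}+Q_p^{1/2+\beta}$ and integrating, we get
\begin{equation}\label{res}
\int_{|x+t|<\jp t/2}|Q_p^s|\,\frac{dx}{\jp x^2}\le Cp^{s_0}\jp t^{-1/2}.
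\end{equation}
All the $p_j$ but a largest one are at most $\min\{b,\frac12\}$. For these, the density of $x$ is $O(\jp x^{-2})$, and so $\E|Q_{p_j}^s|\le Cb^{s_0}$. For the largest one, $p=1-b$, we have $Q_p=p\,|1+(x-ib)/(t+i)|^{-2}$. On $\{|x-ib|\le\frac12\}$ this gives $|Q_p^s-1|\le C|x-ib|^{1/2}$, which has mean $O(\sqrt b)$. On the complement, the density of $x$ is $O(b\jp x^{-2})$, so the contribution to $\E|Q_p^s-1|$ is $O(b)$. This proves the first part of \eqref{k}.

Next,
\[
\E[Q_p^{1/2}]\ge\sqrt p\,\jp t\,\big|\E[(t+x+ip)^{-1}]\big|=\sqrt p,
\]
so $k_{1/2}\ge k_\infty$. For the remaining bound we may assume that $|t|$ is large. On $\{|x|\le\jp t^{1/2}\}$ we have $Q_p^{1/2}=\sqrt p+O(\jp t^{-1/2})$. On the complement, the density of $x$ is $O(\jp x^{-2})$ for every $p$, and the contribution is $O(\jp t^{-1/2})$ by \eqref{res}. This proves \eqref{k}. The bounds \eqref{d1} follow from \eqref{dint}, \eqref{k} and Lemma \ref{l:sinc}.

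For \eqref{d2}, take $s=\frac12+i\theta$ and $d=d(S)$. By \eqref{k} and Cauchy's estimate, replacing $k_s\tilde f_s$ by $k_{1/2}\tilde f_{1/2}$ in \eqref{dint} costs $O(\theta b^{s_0}\phi(S))$. Write $k_{1/2}=k_\infty+(k_{1/2}-k_\infty)$. The constant part is covered by \eqref{sinch}. For the other part, a weighted geometric mean of the two bounds in \eqref{k} gives $k_{1/2}(t)-k_\infty\le Cb^{1/2-2\beta}\jp t^{-\beta}$. Since $|P^{i\theta}-\sinc(\theta d)|\le2\theta d$, this part contributes at most
\[
C\theta d\,b^{1/2-2\beta}\sqrt\eta\int\frac{\eta^\beta\,dy}{|y+S|^{1+\beta}\jp y}.
\]
The integral over $\jp y\ge\jp S/2$ is $O(1/\jp S)$. Elsewhere $|y+S|\ge\jp S/2$, and the integral is at most
\[
\frac C{\jp S}\Big(\frac\eta{\jp S}\Big)^\beta\log(2\jp S)\le\frac{C(1+\log^+\eta)}{\jp S}.
\]
As $d\sqrt\eta/\jp S\asymp\phi(S)$, the bound \eqref{d2} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:step}]
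Let the $z_j$ be independent with law $\mu_n$, and put $N_n=\mu_n(\phi_{s_0})$. We first check that $N_n\asymp e^{-s_0r_n}$. The upper bound follows from \eqref{rn} and $e^{-d(z)}\le\im z$. The lower bound is clear for $n=0$, and for later generations it follows from
\[
\E[(\im\hG_{n+1})^{s_0}]=\E\int\frac{\eta^{s_0}\rho(y)}{|S+y|^{2s_0}}\,dy\le C\,\E[\Phi_{s_0}(S)]=CN_{n+1}.
\]

By Lemma \ref{l:eig}, we can choose $\eps_0$ so that $K\Lambda(s_0)\ge1+2c_1$ for a constant $c_1>0$. Set $Y_j=e^{r_n}\eta_j$, so that $\E[Y_j^{s_0}]\asymp1$. Since $b\eta$ is at most $K$ times the second largest of the $\eta_j$, equations \eqref{exact} and \eqref{d1} give
\[
N_{n+1}\ge\big(1+2c_1-C\,\E[\min\{Y_1,Y_2\}^{s_0}]\big)N_n.
\]
But $N_{n+k}\le CN_n$ for all $k$. So there is a constant $k_0$ such that, among any $k_0$ consecutive generations, there is one at which $\E[\min\{Y_1,Y_2\}^{s_0}]\ge c_2>0$. At such a generation,
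\[
c_2\le\int_0^\infty\PP(Y_1^{s_0}>t)^2\,dt\le\frac{c_2}2+C\,\PP(Y_1^{s_0}>c_2/2),
\]
which is the first part of \eqref{typ}. Now $\im\hG_{n+1}\ge\eta_1/|\omega+S|^2$, and $\omega+S$ is tight uniformly in $n$. Hence a bound $\PP(\im\hG_n\ge x)\ge c$ implies $\PP(\im\hG_{n+1}\ge c'x)\ge c/2$, with $c'$ depending on $c$ but not on $x$. We apply this at most $k_0$ times, starting from such a generation or from generation $0$. As $r_n$ is nondecreasing, this proves the first part of \eqref{typ} for all $n$. One more application, with \eqref{rn}, proves the second part.

Put $D_n=\E[\Delta_{1/2}]$. By \eqref{typ}, \eqref{rn} and tightness, with probability at least $c$ we have $c\le Y_j\le C$ and $|z_j|\le C$ for all $j$. Thus \eqref{d1} gives $D_n\ge cr_ne^{-r_n/2}$. The function $\sinc$ is Lipschitz. So by \eqref{exact} and Lemma \ref{l:delta}, both the upper bound on $D_n$ and \eqref{step} will follow from
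\begin{equation}\label{mombound}
\E\big[b^{1/2-2\beta}(1+\log^+\eta+|d(S)-r_n|)\,\phi(S);\ \eta>0\big]\le Cr_ne^{-r_n/2}.
\end{equation}
Let $Y=e^{r_n}\eta$. Then $d(S)-r_n=2\log\jp S-\log Y$, $\log^+\eta\le|\log Y|$, and
\[
\phi(S)\le Cr_ne^{-r_n/2}(1+|d(S)-r_n|)\sqrt Y/\jp S.
\]
The variable in \eqref{mombound}, divided by $r_ne^{-r_n/2}$, is therefore at most
\[
Cb^{1/2-2\beta}\sqrt Y(1+|\log Y|)^2\le C(bY)^{1/2-2\beta}(1+Y^{3\beta})\le C\sum_{j\ne l}Y_j^{1/2-2\beta}(1+Y_l^{3\beta}).
\]
Both exponents are at most $s_0$, so the last sum has bounded mean by independence.
\end{proof}

\subsection{A rough bound on $r_n$}

Here we impose an absorbing sphere of fixed radius.

\begin{Lemma}\label{l:rough}
If $n\ge1$ and \eqref{window} holds, then $r_n\le Cn^{1/3}$.
\end{Lemma}

\begin{proof}
Say that a law $\nu'$ is a \emph{thinning} of $\nu$ if it is obtained by replacing some part of $\nu$ by its projection. In that case,
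\begin{equation}\label{thin}
\cR^k\nu'(\phi)\le\cR^k\nu(\phi)\qquad\text{for all }k\ge0.
\end{equation}
Indeed, $\phi$ is a mixture of square roots of positive harmonic functions, so it is superharmonic. It is also continuous on $\HH\cup\mathbb S$. The value at the root is a M\"obius function of each boundary value, mapping $\HH$ into $\HH$. So projecting one boundary value can only decrease the mean of $\phi$ at the root, and \eqref{thin} follows by treating the boundary values one at a time.

Let $L=Bn^{1/3}$, where $B$ is a large constant. Put $\theta=1.1\pi/L$ and $\psi=\re\phi_{1/2+i\theta}$. By Lemma \ref{l:sinc}, we have $\psi(i)\ge c$, $\psi\le0$ on $\{L\le d\le1.7L\}$, and $\psi\le e^{-0.8L}$ on $\{d>1.7L\}$. By \eqref{lambda} and \eqref{window}, both $n|\eps|$ and $n|\log\lambda(\theta)|$ are at most $L/20$.

Let $\nu_0$ be the thinning of $\mu_0$ that leaves mass $e^{-2L}$ at $i$. Let $\nu_{j+1}$ be obtained from $\cR\nu_j$ by projecting its restriction to $\{d>L\}$. All these laws are adapted, and repeated use of \eqref{thin} gives $\nu_n(\phi)\le\mu_n(\phi)$. Since $\Delta_{1/2}\ge0$, we have $\nu_j(\phi)\le Ce^{j\eps-2L}$. It follows that for $j\le n$,
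\[
\nu_j(\HH)\le Ce^{L/2}\nu_j(\phi)\le e^{-1.4L}.
\]
The variable $\Delta_{1/2+i\theta}$ is bounded, and it vanishes unless two of the $z_j$ lie in $\HH$. Also $\cR\nu_j(\HH)\le K\nu_j(\HH)$. So by \eqref{exact},
\[
\nu_{j+1}(\psi)\ge\lambda(\theta)\nu_j(\psi)-C\nu_j(\HH)^2-Ke^{-0.8L}\nu_j(\HH)\ge\lambda(\theta)\nu_j(\psi)-Ce^{-2.2L}.
\]
Iterating gives $\nu_n(\psi)\ge ce^{-2.05L}-Cne^{-2.15L}\ge e^{-3L}$ if $B$ is large. Finally, $\psi\le2\phi$ and $\phi(z)\le C(\im z)^{s_0}$. Hence $e^{-3L}\le Ce^{-s_0r_n}$, by \eqref{rn}.
\end{proof}

\section{Proofs of main results}\label{s:main}

\subsection{Proof of Theorem \ref{thm2}}

Choose $\beta$ so small that the exponent $s$ in the theorem is at most $s_0$. In this subsection the depth of the tree is called $N$, so that $|\eps|\le aN^{-2/3}$, and $n$ ranges over $1,\dots,N$. By comparison in the equation $L_\eps'=\pi^2\sigma^2L_\eps^{-2}-2\eps$, we have $L_\eps(t)\asymp t^{1/3}$ for $0<t\le N$.

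When $N$ is bounded, the theorem is immediate. Indeed, $\im\Gamma_N$ then has bounded $s$th moment and exceeds a constant with probability at least $\frac12$, by the tightness argument used for \eqref{typ}. We may therefore suppose that $N$ is larger than any given constant, and in particular that $|\eps|\le\eps_0$. ``For large $n$'' will mean for $n_0\le n\le N$, where $n_0$ is a constant. Statements involving $n+1$ are made for $n<N$.

Since $r_n$ is nondecreasing, $D_j\le CD_n$ for $j\ge n$. Lemma \ref{l:rough} gives
\begin{equation}\label{epsr}
r_n\le Cn^{1/3},\qquad|\eps|\le Cr_n^{-2}.
\end{equation}
Lemma \ref{l:sinc} gives, for all $j\ge0$, $x\ge1$ and $0\le\theta\le\beta$,
\begin{equation}\label{ball}
M_j(\theta)=\int_{\{d\le x\}}\sinc(\theta d(z))\,\phi(z)\,\mu_j(dz)+O(\theta M_j+xe^{-x/2}).
\end{equation}
We also have $|M_j(\theta)|\le2M_j$.

\begin{Lemma}\label{l:A}
We have $cD_n\le M_n\le Cr_n^2D_n$, $M_{n+1}\asymp M_n$ and $r_n\ge\log n-C$.
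\end{Lemma}

\begin{proof}
Equation \eqref{step} with $\theta=0$ reads $e^\eps M_n=M_{n+1}+D_n$. So $M_n\ge cD_n$. By \eqref{typ}, $M_{n+1}\ge cD_{n+1}\ge cD_n$, and hence $M_{n+1}\asymp M_n$. The same equation shows that $\sum_je^{-\eps(j+1)}D_j\le M_0$. Keeping the terms with $j<n^{2/3}$ gives $D_n\le Cn^{-2/3}$, which implies the bound on $r_n$.

Take $\theta=c_3/r_n$, where $c_3$ is a small constant. By \eqref{ball} with $x=r_n$, we have $M_j\le2M_j(\theta)+CD_n$ for every $j$. By \eqref{lambda}, there is an integer $k\asymp r_n^2$ with $\lambda(\theta)^k\le\lambda(0)^k/8$, and $|\eps|k\le C$ by \eqref{epsr}. We iterate \eqref{step} from $n$ to $n+k$, once at $0$ and once at $\theta$. This gives
\[
\lambda(0)^kM_n\le M_{n+k}+CkD_n\le2M_{n+k}(\theta)+CkD_n\le4\lambda(\theta)^kM_n+CkD_n.
\]
Therefore $M_n\le CkD_n$.
\end{proof}

For large $n$, define $R_n\ge12$ by
\[
R_n^3e^{-R_n/2}=M_n.
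\]
This is a smoothed version of $r_n$. By Lemma \ref{l:A} and \eqref{epsr},
\begin{equation}\label{Rn}
R_n=r_n+O(\log r_n),\qquad|R_{n+1}-R_n|\le C\Big(|\eps|+\frac{D_n}{M_n}\Big)\le C\frac{D_n}{M_n}.
\end{equation}
The second part of \eqref{sincphi}, integrated separately over $\{d\le R_n\}$ and $\{d>R_n\}$, shows that $|\partial_\theta M_{n+1}(\theta)|\le CR_nM_n$. So for fixed $\alpha>0$, changing $\theta$ from $\alpha/R_n$ to $\alpha/R_{n+1}$ changes $M_{n+1}(\theta)$ by $O(D_n/R_n)$. With \eqref{step}, we obtain for large $n$
\begin{equation}\label{moving}
M_{n+1}\Big(\frac\alpha{R_{n+1}}\Big)=\lambda\Big(\frac\alpha{R_n}\Big)M_n\Big(\frac\alpha{R_n}\Big)-D_n\Big(\sinc\frac{\alpha r_n}{R_n}+O(R_n^{-1})\Big),
\end{equation}
where the constants may depend on $\alpha$.

\begin{Lemma}\label{l:B}
For large $n$, we have $M_n(\pi/R_n)\asymp M_n\asymp r_n^2D_n$ and $R_n=r_n+O(1)$.
\end{Lemma}

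\begin{proof}
Let $\alpha\in\frac{3\pi}2+2\pi\mathbb N$, so that $\sinc\alpha=-1/\alpha$. Put $Z_n=M_n(\alpha/R_n)$ and $\lambda_n=\lambda(\alpha/R_n)$. By \eqref{Rn} and \eqref{moving}, there is $n_1=n_1(\alpha)$ such that
\begin{equation}\label{Z}
Z_{n+1}\ge\lambda_nZ_n+\frac{D_n}{2\alpha}\qquad\text{for }n\ge n_1.
\end{equation}
In particular, once $Z_n$ is nonnegative, it stays so. Suppose that $Z_{n+1}<0$. Then $Z_j<0$ for $n_1\le j\le n$, and \eqref{Z} gives
\[
\frac{D_n}{2\alpha}\le\lambda_n|Z_n|\le|Z_{n_1}|\prod_{j=n_1}^n\lambda_j.
\]
By \eqref{lambda} and \eqref{epsr}, we have $\log\lambda_j\le(a-c\alpha^2)j^{-2/3}$ and $D_n\ge ce^{-Cn^{1/3}}$, where $c$ and $C$ do not depend on $\alpha$. Fix $\alpha$ so large that $c\alpha^2-a>C$. The last display then forces $n$ to be bounded. Hence $Z_n\ge0$ for large $n$.

Let $u_n=Z_n/(r_n^3e^{-r_n/2})$. The denominator is nonincreasing in $n$, because $r_n\ge6$ is nondecreasing. So for large $n$, \eqref{Z} implies
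\[
u_{n+1}\ge(1-Cr_n^{-2})u_n+cr_n^{-2},\qquad u_n\ge0.
\]
Since $r_n^{-2}\ge cn^{-2/3}$ is not summable, $u_n\ge c$ for large $n$. Together with $Z_n\le2M_n$ and Lemma \ref{l:A}, this gives
\[
Z_n\asymp M_n\asymp r_n^3e^{-r_n/2}\asymp r_n^2D_n,
\]
and therefore $R_n=r_n+O(1)$.

Finally, $\sinc(\alpha t)\le C\sinc(\pi t)$ for $0\le t\le1$, because the left side is negative near $t=1$. By \eqref{ball} with $x=R_n$, it follows that $Z_n\le CM_n(\pi/R_n)+CM_n/R_n$. So $M_n(\pi/R_n)\ge cM_n$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put $y_n=M_n(\pi/R_n)$. By Lemma \ref{l:B}, $\sinc(\pi r_n/R_n)=O(1/R_n)$ and $D_n\asymp y_n/R_n^2$. So \eqref{moving} with $\alpha=\pi$ becomes
\[
y_{n+1}=y_n\big(\lambda(\pi/R_n)+O(R_n^{-3})\big).
\]
Let $X_n=-2\log y_n+6\log R_n$. Then $X_n=R_n+O(1)=r_n+O(1)$, and $\log R_{n+1}-\log R_n=O(R_n^{-3})$ by \eqref{Rn}. Using \eqref{lambda}, we get for large $n$
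\[
X_{n+1}-X_n=\frac{\pi^2\sigma^2}{X_n^2}-2\eps+O(X_n^{-3}).
\]
The sequence $L_n=L_\eps(n)$ satisfies the same relation. Therefore $e_n=X_n-L_n$ satisfies
\[
e_{n+1}-e_n=\pi^2\sigma^2(X_n^{-2}-L_n^{-2})+O(x_n^{-3}),\qquad x_n=\min\{X_n,L_n\}.
\]
If $|e_n|\ge B$ and $x_n\ge B$, then the first term has the sign of $-e_n$ and modulus at least $\pi^2\sigma^2B/(4x_n^3)$. Choose a constant $B$ so large that this exceeds the error term. For large $n$ we have $x_n\ge B$ and $|e_{n+1}-e_n|\le1$, so $|e_{n+1}|\le\max\{|e_n|,B+1\}$. At the first such $n$, which is a constant, $e_n$ is bounded by \eqref{epsr}. We conclude that
\[
r_N=L_\eps(N)+O(1).
\]
By \eqref{rn} with Jensen's inequality, and by \eqref{typ}, we have $\E[(\im\hG_N)^s]\asymp e^{-sr_N}$. Proposition \ref{p:bc} transfers this estimate to $\Gamma_N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Since $\PP(|\Gamma_n|>t)\le2A/t$, it suffices to prove the result with $\im\Gamma_n$ in place of $T_n$. The upper tail follows from Theorem \ref{thm2} and Markov's inequality.

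For the lower tail, apply Theorem \ref{thm2} with $s=\frac18$ and $s=\frac14$, and use the Paley--Zygmund inequality. This gives a constant $c_4\in(0,1)$ such that
\begin{equation}\label{pz}
\PP\big(\im\Gamma_j\ge c_4e^{-L_\eps(n)}\big)\ge c_4\qquad\text{for }0\le j\le n.
\end{equation}
Let $k\le n$, and let $v_0,\dots,v_k$ be a path starting at the root. Put $u_j=\prod_{l=j}^{k-1}(-\Gamma_{v_l})^{-1}$ for $j\le k$, and $u_{k+1}=-\Gamma_{v_k}$. Then $\im\Gamma_n\ge|u_0|^{-2}\im\Gamma_{v_k}$. By \eqref{rec}, $u_j=\zeta_ju_{j+1}-u_{j+2}$, where $\zeta_j$ is the sum of $\omega_{v_j}$ and the values at the children of $v_j$ other than $v_{j+1}$. Hence
\[
|u_0|\le(1+|\Gamma_{v_k}|)\prod_{j<k}(1+|\zeta_j|).
\]
The factors are independent and have bounded moments of order $\frac12$. So the probability that $|u_0|^2>e^x$ for at least one of the $K^k$ paths is at most $C^{k+1}e^{-x/4}$.

The values in generation $k$ are independent copies of $\Gamma_{n-k}$. By \eqref{pz},
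\[
\PP\big(\im\Gamma_n<c_4e^{-L_\eps(n)-x}\big)\le C^{k+1}e^{-x/4}+(1-c_4)^{K^k}\mathbf 1_{\{k<n\}}.
\]
Take $k=\min\{n,\lfloor cx\rfloor\}$ with $c$ small. The right side is then at most $Ce^{-c'x}$. \qed

\subsection{Proof of Corollary \ref{cor}}

The centred Cauchy law of scale $g$ is fixed by $\cR$ exactly when $W=1/g-Kg$. Then $q$ is the Cauchy density of scale $h=W+(K-1)g=1/g-g$, and $dh/dW>0$. The operator $\cL_s$ is jointly analytic in $s$ and $h$, so $\eps$ and $\sigma$ are analytic in $W$.

Write $\Lambda=\Lambda(\frac12)$ and $G(v)=f(-1/v)/\jp v$. The function $G$ is in $L^2(\R)$. It is even, because $q$ is even and $\Lambda$ is simple. By \eqref{B} and Plancherel's theorem,
\[
B(f,f)\,\partial_h\Lambda=\iint G(v)G(w)\,\partial_hq(-v-w)\,dv\,dw=-\frac1{2\pi}\int|k|e^{-h|k|}|\widehat G(k)|^2\,dk<0.
\]
So $\eps'(W)<0$ for all $W$.

Let $U$ have density $q$. We have $\phi(-1/z)=\sqrt{\im z}\int G(v)|z+v|^{-1}dv$, and
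\[
\E|ig+U+v|^{-1}\ge\big|\E[(ig+U+v)^{-1}]\big|=|i/g+v|^{-1}.
\]
So \eqref{eigen} at $z=ig$ gives $\Lambda\ge g$. As $W\to0$ we have $Kg\to\sqrt K>1$, and hence $\eps>0$ for small $W$. In the other direction, $\phi(z)/(\im z)^{1/4}$ is bounded for each $W$, and
\[
\E\Big[\Big(\im\frac{-1}{z+U}\Big)^{1/4}\Big]=(\im z)^{1/4}\,\E|z+U|^{-1/2}\le Ch^{-1/2}(\im z)^{1/4}
\]
with an absolute constant $C$. Iterating \eqref{eigen} gives $\Lambda\le Ch^{-1/2}$, so $\eps<0$ for large $W$. This proves the assertions about $W_c$ and $\gamma$.

If $W=W_c+xn^{-2/3}$ with $x$ bounded, then $\eps n^{2/3}=-\gamma x+O(n^{-2/3})$ and $\sigma=\sigma(W_c)+O(n^{-2/3})$. By \eqref{Ldef} and the implicit function theorem, $L_\eps(1)$ is a smooth function of $(\eps,\sigma)$. Hence $L_\eps(n)=n^{1/3}L_{-\gamma x}(1)+O(n^{-1/3})$, where $\sigma=\sigma(W_c)$ on the right. Condition \eqref{hyp} holds with a single $A$ for all $W$ near $W_c$, so Theorem \ref{thm1} applies. \qed

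\end{document}
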